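# Completeness and reality of the Bethe ansatz for Kac–Moody Gaudin models

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every symmetrizable Kac–Moody algebra, we prove that the number of populations of critical points of master functions equals the corresponding tensor product multiplicity. This holds with natural multiplicities for all positions of the marked points, and without multiplicities when the points are real or generic. More generally, we prove that the Bethe ansatz for the periodic and twisted Gaudin models is complete once collisions of Bethe roots are admitted, and that all solutions are real when the parameters are real. We also count the solutions of the trigonometric equations, including the affine Gaudin equations of quantum KdV.

## 1. Introduction

### 1.1. Setting

Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra with simple roots $\alpha_1,\dots,\alpha_r$. Put $d_i=(\alpha_i,\alpha_i)/2>0$ and $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. Write $w\cdot\lambda=w(\lambda+\rho)-\rho$ and $C(\lambda)=(\lambda,\lambda+2\rho)$. "Dominant" means dominant integral. If $\mu<\nu$ are both dominant, then
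$$C(\nu)-C(\mu)=(\nu+\mu+2\rho,\nu-\mu)>0.\tag{1}$$

Fix dominant weights $\Lambda_1,\dots,\Lambda_n$, distinct *marked points* $z_1,\dots,z_n\in\mathbb C$, and a *twist* $\chi\in\mathfrak h^*$. Put
$$V=\bigotimes_s L(\Lambda_s),\qquad T_i(x)=\prod_s(x-z_s)^{\langle\Lambda_s,\alpha_i^\vee\rangle},\qquad \chi_i=\langle\chi,\alpha_i^\vee\rangle .$$
The Gaudin Hamiltonians on $V$ are $H_s=\chi^{(s)}+\sum_{s'\ne s}\Omega^{(ss')}/(z_s-z_{s'})$. Here $\Omega$ is the Casimir tensor and $\mathfrak h^*$ is identified with $\mathfrak h$.

For $\beta=\sum\beta_i\alpha_i\ge0$, put $m=|\beta|=\sum\beta_i$ and $\mu=\sum\Lambda_s-\beta$. Let $X_\beta$ be the space of tuples $y=(y_1,\dots,y_r)$ of monic polynomials with $\deg y_i=\beta_i$. We call $\mu$ the *weight* of $y$. Let $t_1,\dots,t_m$ be all the roots. If $t_a$ is a root of $y_i$, it has *colour* $i$, and we write $\alpha_a,d_a,\dots$ for $\alpha_i,d_i,\dots$. The tuple is *simple* if all the $t_a$ and $z_s$ are distinct.

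The master function is $\Phi=\Phi_0+\sum_s(\chi,\Lambda_s)z_s-\sum_a(\chi,\alpha_a)t_a$, where
$$\Phi_0=\sum_{s<s'}(\Lambda_s,\Lambda_{s'})\log(z_s-z_{s'})-\sum_{a,s}(\Lambda_s,\alpha_a)\log(t_a-z_s)+\sum_{a<b}(\alpha_a,\alpha_b)\log(t_a-t_b).$$
The Bethe equations are $\partial\Phi/\partial t_a=0$.

Following [ScV, MV1], a *reproduction* in direction $i$ replaces $y_i$ by a solution $\tilde y_i$ of
$$y_i\tilde y_i'-y_i'\tilde y_i=e^{\chi_ix}\,T_i\prod_{j\ne i}y_j^{-a_{ij}}.$$
Components are taken up to nonzero constant factors, so reproductions are reversible. They also make sense for holomorphic germs. For $\chi=0$, a *population* is the set of tuples obtained from one critical point by iterated polynomial reproductions.

**Definition.** A tuple $y\in X_\beta$ is a *Bethe tuple* if, for every $x_0\in\mathbb C$, finitely many reproductions of holomorphic germs at $x_0$ turn $y$ into a tuple of germs none of which vanishes at $x_0$.

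Let $Z_\beta(z,\chi)$ be the set of Bethe tuples. In §2 we give it a natural scheme structure and show that its simple points are exactly the critical points of $\Phi$.

Non-simple tuples cannot be omitted (see [MV3]). For example, take $\mathfrak{sl}_3$, $\Lambda_1=\Lambda_2=\rho$, $z=(1,-1)$ and $\chi=0$. Two reproductions lead from the critical point $(x^3+x,\,x^4+1)$ to $(x^2,x^2)$. By Theorem 1, the latter is the only Bethe tuple of weight $0$.

### 1.2. Results

We consider two cases.

* **Twisted:** $(\chi,\gamma)\neq0$ for all $0<\gamma\le\beta$. Put $\mathcal V=V_\mu$.
* **Periodic:** $\chi=0$ and $\mu$ is dominant. Put $\mathcal V=\operatorname{Sing}V_\mu$, the space of singular vectors. Its dimension is the multiplicity $[V:L(\mu)]$.

**Theorem 1.** *In both cases the following hold for $Z=Z_\beta(z,\chi)$.*

(a) *$Z$ is finite, of length $\dim\mathcal V$.*

(b) *If all $z_s$ and $\chi_i$ are real, then $Z$ is reduced and consists of tuples of real polynomials. It is also reduced for generic complex parameters.*

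(c) *The Schechtman–Varchenko weight function $\omega$ extends to $Z$ and induces an isomorphism $B:\mathcal O(Z)\to\mathcal V$. It carries the Grothendieck residue form to the Shapovalov form, and multiplication by $\partial\Phi/\partial z_s$ to $H_s$. If $Z$ is reduced, the Bethe vectors $\omega(y)$, $y\in Z$, form an orthogonal eigenbasis of $\mathcal V$.*

**Theorem 2.** *Let $\chi=0$. Every population contains exactly one tuple of dominant weight; call this weight its type. Populations of type $\mu$ correspond bijectively to points of $Z_\beta(z,0)$. Hence, for every $z$, their number counted with multiplicity is $[V:L(\mu)]$. For real or generic $z$ there are exactly $[V:L(\mu)]$ of them.*

For the trigonometric equations, assume all $z_s\ne0$, take $\chi=0$, and place an arbitrary weight $\lambda\in\mathfrak h^*$ at $0$. Let $Z^{\rm tr}_\beta(z,\lambda)$ consist of the tuples with no root at $0$ that satisfy the Definition at every $x_0\neq0$, with $x^{\langle\lambda,\alpha_i^\vee\rangle}$ in place of $e^{\chi_ix}$.

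**Theorem 3.** *Suppose $C(\lambda-\gamma)\ne C(\lambda)$ and $C(\lambda+\mu+\gamma)\ne C(\lambda+\mu)$ for all $0<\gamma\le\beta$. Then $Z^{\rm tr}_\beta(z,\lambda)$ has length $\dim V_\mu$. For real or generic $z$ and generic $\lambda$, it is reduced.*

There are two immediate consequences.

*A Bethe algebra.* Through $B$, multiplication by the coefficients of the $y_i$ gives commuting operators on $\mathcal V$. They generate a maximal commutative algebra containing the $H_s$. In the periodic case its characters are the populations of type $\mu$. This is the property that Mukhin and Varchenko conjectured for the Bethe algebra in [MV4].

*Quantum KdV.* Take $\widehat{\mathfrak{sl}}_2$, the basic representation at $z=1$, and $\beta=\beta_0\alpha_0+\beta_1\alpha_1$. By Theorem 3 and the known weight multiplicities [K, Ch. 12], for generic $\lambda$ the number of Bethe tuples is the number of partitions of $\beta_0-(\beta_0-\beta_1)^2$. This is the count predicted for the affine Gaudin description of quantum KdV [FF, MMR]. We do not prove the further expectation in [MMR] that all these tuples are generically simple.

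### 1.3. Earlier work

Varchenko and Wright [VW, §1.3] ask for the number of populations and propose the multiplicity as an informal answer, following [MV1]. Theorem 2 proves this answer.

For finite-dimensional $\mathfrak g$ it was known. The case $\mathfrak{sl}_2$ is due to Scherbak and Varchenko [ScV]. The case $\mathfrak{sl}_N$ is due to Mukhin, Tarasov and Varchenko [MTV1, MTV2]; there the reality statement is the Shapiro conjecture. For all simple $\mathfrak g$, completeness was proved in terms of opers by Feigin, Frenkel and Rybnikov [FFR] and by Rybnikov [R]. Opers are related to populations in [F, MV2]. The higher-rank proofs use the higher Gaudin Hamiltonians, which have no known analogue for general Kac–Moody algebras.

For infinite-dimensional $\mathfrak g$, the best general count I know is the periodic case $n=1$, where there is a single population [MV4]. Grigorev and Mukhin [GM] recently used that case to classify certain monodromy-free Schrödinger operators. Even for $\widehat{\mathfrak{sl}}_2$, the periodic, twisted and trigonometric statements appear in [MMR] as expectations. Theorems 1–3 are new for infinite-dimensional $\mathfrak g$, and the proof is new in finite type.

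### 1.4. Method

The proof has two new ingredients.

1. The closure of the graph of $d\Phi_0$ is smooth, and $\omega$ is regular on it.
2. The orthogonal projector onto the span of the Bethe vectors is constant in $(z,\chi)$. It is rational, has poles only on real hyperplanes, and is bounded at real points. Sending one marked point to infinity then shows that the span is stable under the lowering operators.

Several other ideas are borrowed. The Casimir argument in Lemma 2.2 adapts [MV4]. The vanishing in Proposition 3.1 is a "wheel condition" as in [FS]. The comparison of the Shapovalov form with the Hessian and the residue form at ordinary critical points is due to Varchenko [V1, V2]. Deducing reality from positivity is the idea of [MTV1].

## 2. A smooth variety of solutions

### 2.1. Definition and factorization

Let $P_\beta$ be the space of tuples of polynomials $p=(p_i)$ with $\deg p_i<\beta_i$. Let $\mathrm{Conf}_n$ be the space of $n$ distinct points; we allow $n=0$. Define
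$$\Gamma=\{(z,y,p):\ y\text{ simple},\ \ p_a(t_a)=d_a^{-1}\,\partial\Phi_0/\partial t_a\ \text{ for all }a\}.$$
Let $\mathcal L$ be the closure of $\Gamma$ in $\mathrm{Conf}_n\times X_\beta\times P_\beta$. It is irreducible of dimension $n+m$ and defined over $\mathbb R$. Its points with $y$ simple are exactly those of $\Gamma$.

Scaling and translation give the following identities on $\Gamma$:
$$\sum_s z_s\frac{\partial\Phi_0}{\partial z_s}+\sum_a d_at_ap_a(t_a)=c_\mu:=\tfrac12\Big(C(\mu)-\sum_sC(\Lambda_s)\Big),\tag{2}$$
$$\sum_ad_ap_a(t_a)=0\qquad\text{if }n=0.\tag{3}$$

A *field* is a tuple $\xi=(\xi_i)$ of functions holomorphic near the roots. Let $[\xi]\in P_\beta$ be the tuple of remainders of $\xi_i$ modulo $y_i$. Call $(y,\xi)$ *admissible* if $(z,y,[\xi])\in\mathcal L$. Admissibility is preserved under limits.

For simple $y$, admissibility says exactly that each function
$$R_i=e^{\int\xi_i}\,T_i\prod_jy_j^{-a_{ij}}$$
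has zero residue at every root of $y_i$. For $\xi_i=\chi_i$ these are the Bethe equations, and a reproduction is $\tilde y_i=y_iF$ with $F'=R_i$.

**Factorization.** Divide the marked points and the roots into two subsystems occupying disjoint subsets of $\mathbb C$, so that $y=y^{(1)}y^{(2)}$. Let $\eta^{(k)}_i$ be the logarithmic derivative of $T^{(k)}_i\prod_j(y_j^{(k)})^{-a_{ij}}$. Put
$$p^{(1)}=p+\eta^{(2)}\bmod y^{(1)},\qquad p^{(2)}=p+\eta^{(1)}\bmod y^{(2)}.$$
By the Chinese remainder theorem, this defines a local biholomorphism of the ambient spaces. It identifies $\Gamma$ with $\Gamma^{(1)}\times\Gamma^{(2)}$, and hence $\mathcal L$ with $\mathcal L^{(1)}\times\mathcal L^{(2)}$. In particular,
$$(y,\xi)\text{ is admissible}\iff(y^{(1)},\xi+\eta^{(2)})\text{ and }(y^{(2)},\xi+\eta^{(1)})\text{ are admissible}.\tag{4}$$

Let $\mathcal L(\Lambda,\gamma)$ be the variety for $\beta=\gamma$ and one marked point of weight $\Lambda$, fixed at $0$. A marked point of weight $0$ does not change the closure, so $\mathcal L(0,\gamma)$ is the variety for $n=0$. By factorization and translation, $\mathcal L$ is locally the product of an open subset of $\mathrm{Conf}_n$ with germs of varieties $\mathcal L(\Lambda,\gamma)$. These germs are taken at points where $y=x^\gamma:=(x^{\gamma_1},\dots,x^{\gamma_r})$. There is one factor for each cluster of coinciding points, with $\Lambda=0$ for unmarked clusters.

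### 2.2. Local reproduction

In §§2.2–2.3 we work with $\mathcal L(\Lambda,\gamma)$. We let $D$ be a disc centred at $0$, and $\int$ means $\int_0^x$.

**Lemma 2.1.** *Let $(y,\xi)$ be admissible, with all roots in $D$ and $\xi$ holomorphic near $\bar D$.*

(a) *$R_i$ has a meromorphic primitive $F$ near $\bar D$, and $y_iF$ is holomorphic.*

(b) *Let $F$ be any primitive without zeros on $\partial D$. Write $y_iF=\tilde y_ig$, where $\tilde y_i$ is monic with roots in $D$ and $g$ has no zeros on $\bar D$. Put $\tilde y_j=y_j$ for $j\ne i$, and $\tilde\xi_j=\xi_j-a_{ji}g'/g$ for all $j$. Then $(\tilde y,\tilde\xi)$ is admissible.*

*Proof.* First let $y$ be simple. Then (a) holds because $R_i$ has only double poles without residues.

For all but finitely many primitives $F$, the zeros of $F$ are simple and avoid $0$ and the roots of $y$. Then $\tilde y$ is simple. Up to constant factors, $\tilde R_j=R_jF^{-a_{ji}}$. Thus $\tilde R_i=(-1/F)'$ has no residues.

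Let $t$ be a root of $y_j$ with $j\neq i$. If $a_{ji}=0$, then $R_j$ is unchanged. Otherwise $F'(t)=R_i(t)=0$, so the residue of $\tilde R_j$ at $t$ is still zero. This proves (b) for these $F$.

In general, write $\xi_j=p_j+y_jq_j$. Approximate $(y,p)$ by points of $\Gamma$, keeping $q$ fixed. The primitives, normalized at a point of $\partial D$, converge near $\partial D$. The functions $y_iF$ then converge on $\bar D$ by the maximum principle, which gives (a). Choosing the constants of the approximating primitives generically, we obtain (b) in the limit. ∎

For small $D$, part (b) says that reproductions of germs preserve admissibility.

**Lemma 2.2.** *Let $(x^\gamma,\xi)$ be admissible. Then $\Lambda-\gamma=w\cdot\Lambda$ for a unique Weyl group element $w$. If $\gamma\ne0$, then for some $i$ the primitives of $R_i$ have a pole of order $\kappa\ge1$ at $0$. Reproduction of germs in that direction replaces $\gamma$ by $\gamma-\kappa\alpha_i$, and $w$ by $s_iw$, of length $\ell(w)-1$.*

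*Proof.* By continuity, (2) with $z=0$ gives $C(\Lambda-\gamma)=C(\Lambda)$. If $\gamma\ne0$, then $\Lambda-\gamma$ is not dominant, by (1). So for some $i$ the order $\langle\Lambda-\gamma,\alpha_i^\vee\rangle$ of $R_i$ at $0$ is negative. By Lemma 2.1(a), it equals $-\kappa-1$ with $1\le\kappa\le\gamma_i$.

Reproduction gives an admissible germ with $\tilde\gamma=\gamma-\kappa\alpha_i$, and $\Lambda-\tilde\gamma=s_i\cdot(\Lambda-\gamma)$. Induction on $|\gamma|$ gives $w$. It is unique because $\Lambda+\rho$ is regular dominant. The length drops because $\langle w(\Lambda+\rho),\alpha_i^\vee\rangle=-\kappa<0$. ∎

A germ with $\gamma=0$ is admissible, and reproductions are reversible. Hence a germ is admissible if and only if reproductions lead from it to $\gamma=0$. By (4), **$y$ is a Bethe tuple if and only if $(y,\chi)$ is admissible.**

We therefore define the scheme $Z_\beta(z,\chi)$ by the $m$ equations $p-[\chi]=0$ in the fibre $\mathcal L_z$. The scheme $Z^{\rm tr}_\beta$ is defined in the same way on the open set where no root is $0$, using the field $\xi_i=\langle\lambda,\alpha_i^\vee\rangle/x$.

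### 2.3. Smoothness

**Proposition 2.3.** *Let $\Lambda-\gamma=w\cdot\Lambda$. Then $\mathcal L(\Lambda,\gamma)$ is smooth along $\{y=x^\gamma\}$, and this locus has codimension at least $\ell(w)$.*

*Proof.* We use induction on $\ell(w)$; the case $\gamma=0$ is trivial. Fix $N\ge\max\gamma_j$. Let $M_\gamma$ be the variety of admissible pairs $(y,\xi)$ in which each $\xi_j$ is a polynomial of degree less than $N$. It is isomorphic to $\mathcal L(\Lambda,\gamma)\times\mathbb C^{rN-|\gamma|}$, so it has dimension $rN$. It suffices to prove both claims for $M_\gamma$.

Fix a point $o\in M_\gamma$ with $y=x^\gamma$. Take $i$ and $\kappa$ from Lemma 2.2, and put $\tilde\gamma=\gamma-\kappa\alpha_i$. Choose a primitive $F^0$ of $R_i$, a disc $D$ such that $F^0$ has no zeros on $\bar D$, and a point $x_1\in\partial D$.

For $(y,\xi,c)\in M_\gamma\times\mathbb C$ near $(o,F^0(x_1))$, let $F$ be the primitive of $R_i$ with $F(x_1)=c$. Put $G=1/F$, and take $\tilde y,g,\tilde\xi$ from Lemma 2.1. All these depend holomorphically on $(y,\xi,c)$, by the Cauchy formula and Weierstrass preparation. Define a germ of a holomorphic map $\Psi:M_\gamma\times\mathbb C\to M_{\tilde\gamma}\times\mathbb C$ by
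$$\Psi(y,\xi,c)=\Big(\tilde y,\ \big(\tilde\xi_j\bmod x^{N-\tilde\gamma_j}\tilde y_j\big)_j,\ \frac1{2\pi \sqrt{-1}}\oint_{\partial D}G\,\frac{dx}x\Big).$$

We claim that $d\Psi$ is injective on the Zariski tangent space at the base point. Let $\delta$ be a tangent vector in its kernel. Then $\delta\tilde y=0$, $\delta\tilde\xi_j=O(x^N)$, and the Laurent series of $\delta G$ has zero constant term.

At the base point, $G$ is $x^\kappa$ times a unit. Apply $\delta$ to the identity
$$-G'=g(0)^{-2}\,e^{\int\tilde\xi_i}\,T_i\prod_j\tilde y_j^{-a_{ij}}.$$
This gives $(\delta G)'=G'\cdot(\theta+O(x^{N+1}))$ for a constant $\theta$. Integrating,
$$\delta G/G=\theta+O(x^{N+1}).$$

From $y_i=\tilde y_igG$ we get $\delta y_i/y_i=\delta g/g+\delta G/G$. The right side is holomorphic at $0$. The left side contains only negative powers of $x$. So both vanish. Hence $\delta y=0$ and $\delta g/g=-\theta+O(x^{N+1})$.

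It follows that $\delta\xi_j=\delta\tilde\xi_j+a_{ji}(\delta g/g)'=O(x^N)$, so $\delta\xi=0$. Therefore $\delta F=\delta c$ is constant, and
$$G\,\delta c=-\delta G/G=-\theta+O(x^{N+1}).$$
Since $1\le\kappa\le N$, this forces $\delta c=0$. The claim is proved.

By induction the target is smooth at the image point. Source and target both have dimension $rN+1$. So the source is smooth and $\Psi$ is a local isomorphism. Finally, $\Psi$ maps $\{y=x^\gamma\}\times\mathbb C$ into $\{\tilde y=x^{\tilde\gamma}\}\times\{0\}$, which has codimension at least $(\ell(w)-1)+1$. ∎

By factorization, $\mathcal L$ is smooth over $\mathrm{Conf}_n$, and $\Gamma$ is dense in every fibre.

### 2.4. The boundary in codimension one

Stratify $\mathcal L$ by the pattern of coincidences among roots and marked points. Each cluster has an element $w$ by Lemma 2.2. An unmarked cluster can be translated, so Proposition 2.3 shows that a stratum has codimension at least
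$$\sum_{\rm marked}\ell(w)+\sum_{\rm unmarked}(\ell(w)-1).$$
This sum is zero only on $\Gamma$. It equals one when there is a single nontrivial cluster, in which $k+1$ roots of one colour $i$ meet at a point $\zeta$ of one of two kinds:

* **Type I:** $\zeta=z_s$ and $k=\langle\Lambda_s,\alpha_i^\vee\rangle$.
* **Type II:** $\zeta$ is a root of colour $j\ne i$ and $k=-a_{ij}$.

We construct coordinates near such a point. Put $u=x-\zeta$, and write the relevant factor of $y_i$ as
$$Y=u^{k+1}+c\,h(u),\qquad h=1+h_1u+\dots+h_ku^k.\tag{5}$$
Put $q=(k+1)h-uh'$. At a root of $Y$ we have $Y'=u^kq/h$ and $uY''-kY'=u^{k+1}q'/h$. So in the local factor of $\Gamma$, the equations $p_i=Y''/Y'-k/u$ at the roots become
$$p_i=q'/q\bmod Y.$$

In type I this gives a holomorphic map from a neighbourhood of $\{c=0\}$, in the space of $(c,h_1,\dots,h_k)$, to the local factor of $\mathcal L$. It is an immersion along $c=0$, because $c=Y(0)$ and $h$ is a polynomial function of $q'/q\bmod u^k$.

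The map reaches every point with $Y=u^{k+1}$. Indeed, at such a point $u^{-k-2}e^{\int p_i}$ has no residue, by Lemma 2.1. So $(k+1)e^{\int p_i}$ agrees modulo $u^{k+2}$ with a polynomial $q$ of degree at most $k$.

By smoothness, $c,h_1,\dots,h_k$ are local coordinates. In type II there is one more variable $\zeta$ and one more equation, $p_j=a_{ji}Y'(0)/Y(0)$. Its right side is $a_{ji}h_1$, or $0$ if $k=0$, and so is holomorphic. Thus $\zeta,c,h_1,\dots,h_k$ are local coordinates.

## 3. Bethe vectors and residues

### 3.1. Extension to $\mathcal L$

Normalize the Chevalley generators by $[e_i,f_i]=d_i\alpha_i^\vee$. Let $v_s$ be the highest weight vectors. Let $S$ be the tensor product of the Shapovalov forms, with $S(v_s,v_s)=1$ and $e_i$ adjoint to $f_i$. It is positive definite on the real form of $V$ spanned by monomials in the $f_i$ [K, Theorem 11.7].

The weight function [SV] is
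$$\omega=\sum\ \bigotimes_{s}\frac{f_{a_1}\cdots f_{a_l}\,v_s}{(t_{a_1}-t_{a_2})\cdots(t_{a_{l-1}}-t_{a_l})(t_{a_l}-z_s)}\ \in V_\mu.\tag{6}$$
The sum is over all distributions of $1,\dots,m$ into ordered words $(a_1,\dots,a_l)$, one for each $s$. An empty word contributes $v_s$. The function $\omega$ is symmetric in roots of the same colour.

Put $E_s=\partial\Phi/\partial z_s$. Let $\Delta$ be the determinant of the evaluation map $P_\beta\to\mathbb C^m$, $p\mapsto(p_a(t_a))$, in the monomial basis. It is a product of Vandermonde determinants. Put
$$\vartheta=\frac{dt_1\wedge\dots\wedge dt_m}{\Delta\,\prod_ad_a}.$$
This is a well-defined volume form on the fibres of $\Gamma\to\mathrm{Conf}_n$.

**Proposition 3.1.** *The functions $\omega$ and $E_s$ are regular on $\mathcal L$. The form $\vartheta$ extends to a nowhere vanishing relative volume form on $\mathcal L$.*

*Proof.* Since $\mathcal L$ is smooth, it suffices to check this in codimension one, in the coordinates (5).

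The Jacobian of the coefficients of $Y$ with respect to $(c,h_1,\dots,h_k)$ is $\pm c^k$. The discriminant of $Y$ is $\pm\prod Y'(u_a)$, which is $c^k$ times a unit. Up to a unit, the coefficient of $\vartheta$ is the ratio of these two functions. This proves the claim for $\vartheta$.

The only possibly singular term of $E_s$ occurs in type I. It is $-d_ik\,Y'(0)/Y(0)$, which equals $-d_ikh_1$, or $0$ if $k=0$.

Formula (6) makes sense with arbitrary elements of $\mathfrak n_-$ in place of the $f_a$, and arbitrary vectors in place of the $v_s$. All its poles are simple. The residue at $t_a=t_b$ is the same expression with $a$ deleted and $f_b$ replaced by $[f_a,f_b]$. The residue at $t_a=z_s$ is the same expression with $a$ deleted and $v_s$ replaced by $f_av_s$.

In particular there are no poles between roots of the same colour. So
$$\omega\prod_{a}(t_a-\zeta)=\pm c\,\omega,$$
with the product over the roots of $Y$, is holomorphic and symmetric in those roots. Its value when they all equal $\zeta$ is an iterated residue. This residue vanishes, because it contains $f_i^{k+1}v_s=0$ in type I and $(\operatorname{ad}f_i)^{k+1}f_j=0$ in type II.

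Hence $c\,\omega$ lies in the ideal generated by the non-leading coefficients of $Y$. By (5) they are all divisible by $c$. ∎

The same proof applies if we add tensor factors with arbitrary highest weights at further points, as long as no root meets those points.

### 3.2. Two classical identities

In this subsection the tensor factors may be arbitrary highest weight modules. Write $\operatorname{Hess}=\det(\partial^2\Phi/\partial t_a\partial t_b)$.

**Lemma 3.2.** *If $y,y^*$ are simple critical points, then $S(\omega(y),\omega(y^*))$ equals $\operatorname{Hess}(y)$ for $y=y^*$, and $0$ otherwise.*

*Proof* (cf. [V1]). Let $t,t^*$ be the roots. Give the edges $as$ and $ab$ the weights
$$q_{as}=\frac{(\Lambda_s,\alpha_a)}{(t_a-z_s)(t^*_a-z_s)},\qquad q_{ab}=\frac{-(\alpha_a,\alpha_b)}{(t_a-t_b)(t^*_a-t^*_b)}.$$
Define $M(t,t^*)$ by $M_{ab}=-q_{ab}$ for $a\neq b$, and $M_{aa}=\sum_sq_{as}+\sum_{b\ne a}q_{ab}$.

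To pair two words applied to $v_s$, move the letters of the first word across one at a time. The result is a sum over colour-preserving matchings of the letters. After identifying matched letters, each matching contributes
$$\prod_a\Big((\Lambda_s,\alpha_a)-\sum_b(\alpha_a,\alpha_b)\Big),$$
where $b$ runs over the letters to the right of $a$ in both words. Expanding this product assigns to each $a$ a parent, either $s$ or such a $b$. So we obtain a sum over forests rooted at the marked points.

Fix a forest. Sum the scalar factors in (6) over all orderings of its trees in which every vertex precedes its parent. The result is $\prod_a(t_a-t_{{\rm parent}(a)})^{-1}$, with $t_s:=z_s$. To see this, remove a leaf $a$ and use induction. Inserting $a$ between consecutive letters $b,b'$ multiplies a term by $(t_a-t_{b'})^{-1}-(t_a-t_b)^{-1}$, with the second summand absent at the front of the word. The sum over the allowed positions telescopes.

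The matrix-tree theorem now gives
$$S(\omega(t),\omega(t^*))=\sum_\sigma\det M(t,\sigma t^*),$$
where $\sigma$ runs over colour-preserving permutations. Directly from the definitions, $M(t,t)$ is the Hessian matrix and
$$\nabla\Phi(t)-\nabla\Phi(t^*)=M(t,t^*)(t-t^*).$$
So $\det M$ vanishes on any pair of distinct critical points in $\mathbb C^m$. ∎

We also use the classical eigenvector theorem for symmetrizable $\mathfrak g$ ([SV, §7], [RV]; see [LVY, Appendix A]). It says that, for $\chi=0$, every simple nondegenerate critical point satisfies
$$H_s\,\omega(y)=E_s(y)\,\omega(y).\tag{7}$$

The same identity for any $\chi$ follows by a limit. Add a Verma module of highest weight $\lambda=-\zeta\chi$ at a point $\zeta\to\infty$. The new Bethe equations tend to the twisted ones, so a nondegenerate solution deforms. Take the component of (7) along $v_\lambda$.

The Cartan part of the new term of $H_s$ tends to $\chi^{(s)}$. The rest of that term contributes $O(1/\zeta)$. Indeed, it has the factor $1/(z_s-\zeta)$, and it acts on components of (6) that are $O(1/\zeta)$. Moreover, the coefficient of $v_\lambda$ in $e_\alpha f_{a_1}\cdots f_{a_l}v_\lambda$ is linear in $\lambda$, being the value of $\lambda$ on an iterated commutator.

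### 3.3. The residue form

Suppose $Z=Z_\beta(z,\chi)$ is finite. Let $\phi_1,\dots,\phi_m$ be the coefficients of $p-[\chi]$. For $g\in\mathcal O(Z)$ define
$$\tau(g)=\sum_{y\in Z}\operatorname{Res}_y\frac{g\,\vartheta}{\phi_1\cdots\phi_m},\qquad B(g)=\tau(g\,\omega)\in V_\mu.$$
We use two standard facts about Grothendieck residues [GH, Ch. 5]. The form $\tau(gh)$ is nondegenerate. Sums of residues vary holomorphically when the equations are deformed.

**Proposition 3.3.** *If $Z$ is finite, then*
$$S(Bg,Bh)=\tau(gh),\qquad H_sBg=B(E_sg).\tag{8}$$
*The map $B$ is injective, and $\omega(y)\ne0$ for all $y\in Z$. If the $z_s$ and $\chi_i$ are real, then $Z$ is reduced and all its points are real.*

*Proof.* Choose distinct points $\zeta_1,\dots,\zeta_m$ away from the marked points and from the roots of all $y\in Z$. For $\epsilon=(\epsilon_1,\dots,\epsilon_m)\in(\mathfrak h^*)^m$, deform the field to
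$$\xi_i=\chi_i+\sum_k\frac{\langle\epsilon_k,\alpha_i^\vee\rangle}{x-\zeta_k}.$$
This amounts to adding Verma modules $M(\epsilon_k)$ at the points $\zeta_k$.

We work in a small neighbourhood of $Z$ in $\mathcal L_z$. For each $y$ there, the affine map $\epsilon\mapsto[\xi]\in P_\beta$ is surjective. So the solutions $(y,p,\epsilon)$ of $p=[\xi]$ form an affine bundle over this neighbourhood. Its total space is smooth, of the same dimension as the $\epsilon$-space. The part lying over $\mathcal L_z\setminus\Gamma$ has smaller dimension. By Sard's theorem, for almost all small $\epsilon$, all nearby solutions are simple nondegenerate critical points of the enlarged master function.

At such a point, evaluating $p-[\xi]$ at the roots gives $d\phi_1\wedge\dots\wedge d\phi_m=\operatorname{Hess}\cdot\,\vartheta$. Thus the deformed residue is
$$\tau_\epsilon(g)=\sum_y g(y)/\operatorname{Hess}(y),$$
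where we have extended $g$ to the neighbourhood.

Identify each $M(\epsilon_k)$ with $U(\mathfrak n_-)$. The enlarged weight function $\hat\omega$ is then independent of $\epsilon$, and it is holomorphic near $Z$. The enlarged $S$, $H_s$ and $E_s$ are polynomial in $\epsilon$. Lemma 3.2 and (7) give (8) for $\tau_\epsilon$ and $\hat\omega$.

Let $\epsilon\to0$ and apply the projections $M(0)\to\mathbb C$. They preserve $S$, intertwine the $H_s$, and send $\hat\omega$ to $\omega$. This proves (8).

Nondegeneracy of $\tau$ makes $B$ injective. For $y\in Z$, it also gives $g\ne0$ with $\tau(gh)=h(y)$ for all $h$. Then $\omega(y)=Bg\neq0$.

For real parameters, $Z$, $\tau$ and $B$ are defined over $\mathbb R$. Every nonzero real $g$ then satisfies $\tau(g^2)=S(Bg,Bg)>0$. So the real form of $\mathcal O(Z)$ has no nilpotents. It has no factor $\mathbb C$ either, since such a factor contains nonzero $g,h$ with $g^2+h^2=0$. Hence it is a product of copies of $\mathbb R$. ∎

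If $Z$ is reduced, apply (8) to the indicator functions of its points. This shows that the $\omega(y)$ are orthogonal eigenvectors of nonzero norm, and that
$$\Pi:=\tau(\omega\otimes\omega)=\sum_{y\in Z}\frac{\omega(y)\otimes\omega(y)}{S(\omega(y),\omega(y))}.\tag{9}$$
Under the identification given by $S$, this is the orthogonal projector onto their span.

**Flatness.** Let the parameters range over a smooth connected variety $\mathcal B$. Suppose the family of schemes $Z$ is proper over $\mathcal B$. Being affine over $\mathcal B$, it is then finite. It is cut out by $m$ equations in a smooth variety of dimension $\dim\mathcal B+m$. So it is Cohen–Macaulay of pure dimension $\dim\mathcal B$, and hence flat. Therefore the length of $Z$ is constant, and $Z$ is reduced on a Zariski open subset of $\mathcal B$. The same applies to $Z^{\rm tr}$.

## 4. Proof of Theorem 1: the twisted case

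Let $\mathcal B\subset\mathbb C^n\times\mathbb C^r$ be the set of $(z,\chi_1,\dots,\chi_r)$ with distinct $z_s$ and $(\chi,\gamma)\ne0$ for $0<\gamma\le\beta$. It is the complement of finitely many real hyperplanes.

**Step 1: roots stay near the marked points.** Consider a sequence of Bethe tuples with arbitrary marked points, whose twists converge to an allowed twist $\chi$. We claim that every root stays at bounded distance from the set of marked points.

Otherwise, along a subsequence, some nonempty group of roots has bounded diameter while its distance to all other roots and marked points tends to infinity. Let $\gamma$ be the sum of the $\alpha_a$ over this group. Translate the group to a bounded region and pass to a limit. The field $\eta$ of the other points tends to zero. By (4), the limit is admissible for the field $\chi$ with $n=0$. Then (3) gives $(\chi,\gamma)=0$, a contradiction.

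In particular, the family is proper, hence finite and flat, over $\mathcal B$. Proposition 3.3 now gives (b).

**Step 2: the projector is constant.** The tensor $\Pi$ is holomorphic on $\mathcal B$, and it is rational by (9). So its entries are polynomials divided by products of real linear forms.

At real points of $\mathcal B$, $\Pi$ is an orthogonal projector in a fixed Euclidean space. Its entries are therefore bounded there. A pole along a real hyperplane would make an entry unbounded near a generic real point of that hyperplane. So the entries are polynomials. Being bounded on $\mathbb R^{n+r}$, they are constant.

From now on take $z$ real and all $\chi_i>0$, which is allowed for every $\beta$. Let $W(\Lambda_1,\dots,\Lambda_n)\subset V$ be the span of all Bethe vectors for all $\beta$. We have shown that it does not depend on $z$.

**Step 3: separating a marked point.** We prove that
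$$W(\Lambda_1,\dots,\Lambda_{n+1})=W(\Lambda_1,\dots,\Lambda_n)\otimes W(\Lambda_{n+1}).\tag{10}$$

Put $z_{n+1}=1/\epsilon$. For a decomposition $\beta=\beta^{(1)}+\beta^{(2)}$, let $\mathcal L^{(1)}$ be the variety for $\beta^{(1)}$ and the fixed points $z_1,\dots,z_n$. Let $\mathcal L^{(2)}=\mathcal L(\Lambda_{n+1},\beta^{(2)})$. For $y=y^{(1)}(x)\,y^{(2)}(x-1/\epsilon)$, factorization turns the equations of $Z$ into the following equations on $\mathcal L^{(1)}\times\mathcal L^{(2)}$:
$$p^{(1)}=[\chi+\eta^{(2)}(x-1/\epsilon)],\qquad p^{(2)}=[\chi+\eta^{(1)}(x+1/\epsilon)].$$

These equations are holomorphic at $\epsilon=0$. There they define the product of the two Bethe schemes, which is reduced. By the implicit function theorem, each pair $(y^{(1)},y^{(2)})$ of Bethe tuples deforms uniquely to a Bethe tuple $y(\epsilon)$. By Step 1, for small $\epsilon$ every Bethe tuple arises in this way.

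Regard $\omega$ as a function of $\epsilon$ and of a point of $\mathcal L^{(1)}\times\mathcal L^{(2)}$. It is holomorphic for small $\epsilon\neq0$ by Proposition 3.1. It is also holomorphic near $\Gamma^{(1)}\times\Gamma^{(2)}\times\{0\}$, because each factor in (6) that joins the two subsystems is $\pm\epsilon+O(\epsilon^2)$. The remaining set has codimension at least two. So $\omega$ is holomorphic at $\epsilon=0$, and identities for its Taylor coefficients can be checked on $\Gamma^{(1)}\times\Gamma^{(2)}$.

In particular, $\omega(y(\epsilon))\to\omega(y^{(1)})\otimes\omega(y^{(2)})$. By Step 2, these limits lie in the left side of (10). They are linearly independent, and in each weight their number is the dimension of that side. This proves (10).

**Step 4: stability under $f_i$.** Apply Step 3 to the two weights $\Lambda$ and $\rho$. Let $y^{(1)}$ be any Bethe tuple for $\Lambda$. Let $y^{(2)}$ have a single root, of colour $i$, at $-1/\chi_i$; this solves its Bethe equation. By (10), for small real $\epsilon\ne0$ the component of $\omega(y(\epsilon))$ in $L(\Lambda)\otimes v_\rho$ lies in $W(\Lambda)\otimes v_\rho$.

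In this component, the distant root belongs to the word acting on $v_\Lambda$. If it is the first letter, it contributes $f_i\cdot(\epsilon+O(\epsilon^2))$. In any other position it occurs in two denominators and contributes $O(\epsilon^2)$. So the component is
$$\epsilon\,f_i\,\omega(y^{(1)})\otimes v_\rho+O(\epsilon^2).$$
Hence $f_iW(\Lambda)\subset W(\Lambda)$ for every $i$. Also $v_\Lambda\in W(\Lambda)$, since it is the Bethe vector for $\beta=0$. Therefore $W(\Lambda)=L(\Lambda)$.

By (10), $W(\Lambda_1,\dots,\Lambda_n)=V$. So $Z$ has $\dim V_\mu$ points for our real parameters. Flatness gives (a) on all of $\mathcal B$, and Proposition 3.3 gives (c). ∎

## 5. Proof of Theorem 1: the periodic case

Let $\chi=0$, and let $y$ be a Bethe tuple of any weight $\nu$. By Lemma 2.1(a), applied at each point, $R_i$ has a rational primitive $F$ and $y_iF$ is a polynomial. The degree $\langle\nu,\alpha_i^\vee\rangle$ of $R_i$ is therefore not $-1$.

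Replacing $y_i$ by $y_i(c_1F+c_2)$ gives a projective line of Bethe tuples, the *$i$-line* through $y$. Exactly one point of this line has lower degree than the others. The two weights on the line are exchanged by the shifted action of $s_i$. The tuple $y$ is the lower point if and only if $\langle\nu,\alpha_i^\vee\rangle\ge0$.

Lowering degrees repeatedly, we reach a Bethe tuple of dominant weight $\nu^+$, with
$$\nu^+\ge\nu,\qquad C(\nu^+)=C(\nu).\tag{11}$$

By Proposition 3.1, identity (2) holds on all of $\mathcal L$. Hence
$$\sum_sz_sE_s=c_\mu\quad\text{in }\mathcal O(Z_\beta(z,0)).\tag{12}$$

**Lemma 5.1.** *Let $\mu$ be dominant. Consider a sequence of Bethe tuples of weight $\mu$ whose marked points converge in $\mathrm{Conf}_n$ and whose twists tend to $0$. If $\sum z_sE_s\to c_\mu$ along the sequence, then the roots are bounded.*

*Proof.* Pass to a subsequence along which every root converges or tends to infinity. Let $\gamma$ be the sum of the $\alpha_a$ over the escaping roots. Their field, and their contribution to each $E_s$, tend to zero. By (4), the other roots converge to a Bethe tuple of weight $\nu=\mu+\gamma$ with zero twist.

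By continuity of $E_s$ and by (12) for this tuple, $\sum z_sE_s\to c_\nu$. So $C(\nu^+)=C(\nu)=C(\mu)$ and $\nu^+\ge\nu\ge\mu$. By (1), $\gamma=0$. ∎

By (12) and Lemma 5.1, the family $Z_\beta(z,0)$ is proper, hence finite and flat, over $\mathrm{Conf}_n$. Proposition 3.3 gives (b).

For $\chi=0$, put
$$K=\sum_sz_sH_s=\sum_{s<s'}\Omega^{(ss')}.$$
The module $V$ is a direct sum of modules $L(\nu)$ with $\nu$ dominant, and $K$ acts on $L(\nu)$ by $c_\nu$ [K, §§2.6, 10.7]. By (1), the $c_\mu$-eigenspace of $K$ in $V_\mu$ is $\operatorname{Sing}V_\mu$. So (8) and (12) show that $B$ embeds $\mathcal O(Z)$ in $\operatorname{Sing}V_\mu$.

For the opposite inequality, take $z$ real and $\chi=\epsilon\rho$ with $\epsilon\downarrow0$. By §4, the normalized Bethe vectors form an orthonormal basis of $V_\mu$. Along a subsequence they converge to an orthonormal eigenbasis of $K$.

Exactly $\dim\operatorname{Sing}V_\mu$ of the limit vectors have eigenvalue $c_\mu$. By Lemma 5.1, after passing to a further subsequence, the corresponding tuples converge to points $y\in Z_\beta(z,0)$. Since $\omega$ is continuous on $\mathcal L$ and $\omega(y)\ne0$, each of these limit vectors is proportional to its $\omega(y)$. So the points $y$ are distinct.

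This proves (a) for real $z$. Flatness gives (a) for all $z$, and Proposition 3.3 gives (c). ∎

## 6. Proof of Theorem 2

**Populations consist of Bethe tuples.** Critical points are Bethe tuples, and reproductions preserve this property. This remains true under the convention of [MV1], which lets non-interacting particles coincide. In that case, reproduce once in each colour that vanishes at $x_0$.

**Every Bethe tuple lies in a population.** Call $x_0$ *bad* if it is a marked point carrying a root, or an unmarked point carrying at least two roots. If $x_0$ is bad, Lemma 2.2 gives a direction in which $F$ has a pole at $x_0$. Reproduce in this direction with a generic integration constant.

The zeros of $F$ are then simple and avoid the old roots and the marked points. So the total number of roots at bad points decreases. After finitely many steps we reach a simple Bethe tuple, which is a critical point.

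**Uniqueness of the dominant tuple.** By §5, every population contains a tuple of some dominant weight $\mu$. All its weights have the form $w\cdot\mu$, and only $\mu$ is dominant among these. Let $Z(w)$ be the set of all Bethe tuples of weight $w\cdot\mu$, and call $\ell(w)$ their *length*. On each line, the lower point has some length $l$ and the others have length $l+1$.

Take a reduced word $w=s_{i_l}\cdots s_{i_1}$. Passing successively to the lower point in the directions $i_l,\dots,i_1$ defines a map $\pi:Z(w)\to Z(1)$. It is continuous, because each step solves an injective linear system. Each fibre is a continuous image of $\mathbb C^l$, parametrized by the integration constants. Since $Z(1)$ is finite, the fibres are the connected components of $Z(w)$.

We show by induction on $l$ that $\pi$ does not depend on the reduced word. This is clear for $l\le1$, so let $l\ge2$. By induction, $\pi$ is well defined in lengths less than $l$. It is therefore constant on each line whose points all have length less than $l$.

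Consider the closure of the fibre over $y$, in a product of projective spaces of polynomials of bounded degree. It contains $y$, because the lower point of a line is a limit of the other points. Suppose it contains $y^*\in Z(1)$.

Every point of the fibre is the end of a chain $y=y^0,y^1,\dots,y^l$ in which $y^{k-1}$ and $y^k$ lie on a common $i_k$-line. This is a closed condition. It says that the components $j\neq i_k$ agree, and that the Wronskian of the $i_k$-th components is a multiple, possibly zero, of the prescribed product. By compactness, $y^*$ is also the end of such a chain, with repetitions allowed.

Points of the $k$-th line have length at most $k$. Points of the last line have length at most $1$, since it contains $y^*$. So $\pi$ is constant along the chain, and $y^*=y$. Thus $y$ is determined by the connected component, independently of the word. This completes the induction.

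It follows that $\pi$ is constant on every line, and hence on every population. It is the identity on $Z(1)$. So each population contains exactly one dominant tuple. The counting statements now follow from Theorem 1. ∎

## 7. Proof of Theorem 3

The allowed pairs $(z,\lambda)$ form the complement of finitely many hyperplanes. We show that the family $Z^{\rm tr}_\beta$ is proper over it. Take a sequence of solutions with convergent parameters, along which every root has a limit in $\mathbb P^1$.

Consider the group of roots tending to $0$, or the group tending to $\infty$. Let $\gamma$ be the sum of its $\alpha_a$. By (4), the group is admissible with $n=0$ for the field $\xi_i=\langle\lambda,\alpha_i^\vee\rangle/x+\eta_i$, where $\eta$ is the field of the other points. By (2),
$$\sum_ad_at_a\xi_a(t_a)=\tfrac12C(-\gamma).$$

For the group at $0$, the left side tends to $(\lambda,\gamma)$. This gives $C(\lambda-\gamma)=C(\lambda)$. For the group at $\infty$, it tends to $(\lambda+\mu+\gamma,\gamma)$. This gives $C(\lambda+\mu+\gamma)=C(\lambda+\mu)$. By hypothesis, both groups are empty. So the family is finite and flat.

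To compute its length, take $z$ real and $\lambda$ dominant with all $\langle\lambda,\alpha_i^\vee\rangle$ large. Such a $\lambda$ is allowed, and $\lambda+\mu$ is dominant. Consider the periodic scheme for the weights $\lambda,\Lambda_1,\dots,\Lambda_n$ at the points $0,z_1,\dots,z_n$. Its tuples have no root at $0$, by Lemma 2.2 and the condition $C(\lambda-\gamma)\ne C(\lambda)$. By factorization it is therefore $Z^{\rm tr}_\beta(z,\lambda)$.

By Theorem 1, this scheme is reduced, of length $[L(\lambda)\otimes V:L(\lambda+\mu)]$. For large $\lambda$, the module $L(\lambda)$ and the relevant summands of $L(\lambda)\otimes V$ agree with Verma modules down to depth $\beta$. Comparing characters shows that this multiplicity is $\dim V_\mu$. Flatness and openness of the reduced locus finish the proof. ∎
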